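\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,url}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Tr}{\operatorname{Tr}}
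\newcommand{\Nm}{\operatorname{Nm}}

\newenvironment{ProofOf}[1]{\par\medskip\noindent{\em Proof of #1.}}%
  {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{thm}[Proposition]{Theorem}
\newtheorem{lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}

\begin{document}

\title[Curves with three marked points]%
{Isotropic models and Selmer groups \\ of curves with three marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the $2$-Selmer group of an elliptic curve over $\Q$ with
  three marked points has average size exactly $24$. The same holds for
  Jacobians of hyperelliptic curves of any genus with three marked
  points. In particular the average rank in these families is bounded.
  In place of a coregular representation we use an isotropic
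  Grassmannian, for which we prove a minimisation theorem, a cusp
  estimate and a geometric sieve.
\end{abstract}

\maketitle

\renewcommand{\theenumi}{\roman{enumi}}

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$. An element of its $2$-Selmer
group can be written down as a binary quartic. By a minimisation
theorem (see \cite{CFS}) the quartic can be taken to have integer
coefficients, and essentially the same discriminant as $E$. Counting
Selmer elements then becomes a matter of counting lattice points. This
is how Bhargava and Shankar \cite{BS} showed that the $2$-Selmer group
has average size $3$.

The same question may be asked for curves with marked points. Here the
usual approach needs a {\em coregular} representation, that is, one
whose invariants form a polynomial ring, with orbits describing the
Selmer elements. For one and two marked points these are the
$(2,2)$-forms and the $2\times2\times2\times2$ hypercubes of \cite{BH1}.
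Fisher and Radi\v{c}evi\'c \cite{FR} give minimisation algorithms and
theorems for them. Bhargava and Ho \cite{BH2} show that the $2$-Selmer
groups in these two families have average size at most $6$ and at most
$12$. Their list of families stops at two marked points. So, up to the
hyperelliptic involution, do the results for hyperelliptic curves of
Bhargava and Gross \cite{BG}, Shankar and Wang \cite{SW}, Shankar
\cite{Sh} and Laga \cite{La}. In this article we treat three marked
points, in every genus, and we determine the average exactly.

Fix $g\ge1$, and put $n=2g+2$ and $N=2n-1$. Let $\BB$ be the space of
tuples $b=(f;c_1,c_2,c_3)$, where $f=\sum f_jx^{n-j}z^j$ is a binary
form of degree $n$ and
\[ f(1,0)=c_1^2,\qquad f(0,1)=c_2^2,\qquad f(1,1)=c_3^2. \]
This is an affine space, with co-ordinates
$c_1,c_2,c_3,f_2,\ldots,f_{n-1}$. We write $\Delta$ for the discriminant
of $f$, and call $b$ {\em non-singular} if $c_1c_2c_3\Delta\ne0$. In that
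case $C_b:y^2=f(x,z)$ is a curve of genus $g$ with three marked points,
and we write $J_b$ for its Jacobian. We say that $b\in\BB(\Z_p)$ is {\em
minimal} unless $p^2\mid f$ and $p$ divides every $c_i$. The {\em height}
is $\hgt(b)=\max|f_j|^{1/2}$. Let $\FF(B)$ be the set of non-singular
$b\in\BB(\Z)$ that are minimal at all primes and have height at most $B$.

Consider double covers of $\PP^1$ of genus $g$ over $\Q$, equipped with
three unramified rational points having distinct images. Each
isomorphism class occurs exactly twice in $\bigcup\FF(B)$, the two
tuples differing by the sign of $(c_1,c_2,c_3)$. When $g=1$ these objects
are the elliptic curves $E$ with distinct non-zero points
$P_1,P_2,P_3\in E(\Q)$, none of which is the sum of the other two. (The
fibres of the double cover are the pairs of points with sum
$P_1+P_2+P_3$.)

\begin{thm}
\label{main}
For every $g\ge1$ we have
\[ \lim_{B\to\infty}\frac1{|\FF(B)|}\sum_{b\in\FF(B)}|\Sel_2(J_b)|=24. \]
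\end{thm}

\begin{Corollary}
\label{cor}
The rank of $J_b(\Q)$ is at least $3$ for a set of $b$ of density one.
The limsup of the average rank is at most $9/2$. For $r\ge4$, the curves
of rank at least $r$ have upper density at most $16/(2^r-8)$. In
particular at least a third of the curves have rank $3$ or $4$.
\end{Corollary}

The value $24=3\cdot2^3$ is the one suggested by the heuristics of Poonen
and Rains \cite{PR}. As far as we know, no bound for the average rank in
these families had been proved, for any $g$.

We start from the description of $\Sel_2(J_b)$ by pencils of quadrics,
due to Wang \cite{Wa} and Bhargava, Gross and Wang \cite{BGW}. The marked
points single out three members $Q_1,Q_2,Q_3$ of the pencil. These are
split, and may be scaled to have sum zero. For example if $g=1$ then we
have three $2\times2$ matrices of linear forms in four variables, whose
determinants sum to zero. Such triples do not form a linear space, and
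they are very sparse in the space of all pencils. However the relation
$Q_1+Q_2+Q_3=0$ says that a certain $n$-dimensional subspace of a split
quadratic space of dimension $3n$ is isotropic. Selmer elements therefore
give rational points on a flag variety, and these can be counted.

Orbits on a non-linear variety, namely an invariant quadric, were
previously counted by Alp\"oge, Bhargava and Shnidman \cite{ABS}. Our
overall plan (a main term given by a Tamagawa number, a cusp, and a
sieve) is that of \cite{BS}.

We set up the models and prove the minimisation theorem in
Section~\ref{sec:models}. In Section~\ref{sec:grass} we prove a geometric
sieve for the isotropic Grassmannian, and in Section~\ref{sec:cusp} we
bound the cusp, by a calculation that works the same for all $g$. The
difficulty in passing from an upper bound to an exact average comes from
large primes whose square divides $\Delta$. We deal with these in
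Section~\ref{sec:node}, where Poitou--Tate duality is used to move to a
different rational orbit that the sieve can detect. The proof is
completed in Section~\ref{sec:avg}.

Implied constants may depend on $g$, and a {\em large} prime is one
exceeding a constant depending only on $g$.

\section{Isotropic models}
\label{sec:models}

Let $V_0$ be the lattice with basis
$e_1,\ldots,e_{g+1},e_1',\ldots,e_{g+1}'$ and the split symmetric
bilinear form for which $e_j$ is dual to $e_j'$. Let $V$ be the
orthogonal sum of three copies of $V_0$. We write $X$ for the variety of
totally isotropic subspaces $W\subset V$ of dimension $n$, and
$Y\subset\wedge^nV$ for the cone over $X$ with its vertex removed. Thus
$Y(\Z_p)$ consists of primitive vectors. The Picard group of $X$ is
generated by $\OO(1)$. The tangent space at $W$ is an extension of
$\wedge^2W^*$ by $\Hom(W,W^\perp/W)$, and so the anticanonical bundle is
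$\OO(N)$.

Let $K$ be a field of characteristic zero. A {\em model} over $K$ is a
point $w=w_1\wedge\cdots\wedge w_n\in Y(K)$. Projecting the $w_j$ to the
three copies of $V_0$ gives $n\times n$ matrices $M_1,M_2,M_3$. Let $Q_i$
be the pull-back of the form on $V_0$ by $M_i$. Then $Q_1+Q_2+Q_3=0$. We
put $\disc Q=(-1)^{n/2}\det Q$ and
\[ f=\disc(xQ_1+zQ_2),\qquad c_i=\det M_i. \]
These depend only on $w$, and define a point $b\in\BB(K)$ that we call
the {\em invariants} of $w$. Scaling $w$ by $\lambda$ multiplies $c_i$ by
$\lambda$ and $f$ by $\lambda^2$. We call $w$ non-singular if $b$ is.

Let $H=\SO(V_0)^3/\mu_2$, a split semisimple group over $\Z$. An element
of $H(K)$ is a triple of similitudes $h_i$ of $V_0$, with a common
multiplier $\nu$ and determinant $\nu^{n/2}$, taken up to scalars. It acts
on $Y$ by $\nu^{-n/2}\wedge^n(h_1\oplus h_2\oplus h_3)$, and this
preserves the invariants. Similarly $(\SL_n/\mu_2)(K)$ acts on pairs
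$(Q_1,Q_2)$, which we call {\em pencils}, by $Q\mapsto\nu\gamma^TQ\gamma$
where $\det\gamma=\nu^{-n/2}$.

\begin{lemma}
\label{orbits}
Let $b\in\BB(K)$ be non-singular. The $H(K)$-orbits of models with
invariants $b$ correspond bijectively to those $(\SL_n/\mu_2)(K)$-orbits
of pencils with $\disc(xQ_1+zQ_2)=f$ for which $Q_1$, $Q_2$ and $Q_1+Q_2$
are split. The stabilisers agree.
\end{lemma}
\begin{proof}
If $Q_i$ is split then it is the pull-back by some $M_i$. We have
$\det M_i=\pm c_i$, and the sign may be corrected by a reflection. If
$M_i$ and $M_i'$ give pencils related by $(\gamma,\nu)$, then
$h_i=M_i'\gamma^{-1}M_i^{-1}$ defines an element of $H(K)$ relating the
models. Every such element arises in this way.
\end{proof}

Suppose that $b$ is non-singular, and write $J=J_b$. The operator
$T=Q_1^{-1}Q_2$ is self-adjoint for each $Q_i$, and has characteristic
polynomial $\chi(T)=f(T,-1)/c_1^2$. So $W$ is free of rank one over the
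\'etale algebra $L=K[T]/(\chi)$. Let
$\tau(\lambda)=\Tr_{L/K}(\lambda/\chi'(T))$. This is the coefficient of
$T^{n-1}$ in $\lambda$. If $u$ generates $W$ then
\begin{equation}
\label{alpha}
Q_1(\lambda u,u)=\tau(\alpha\lambda)\quad\text{ for all }\lambda\in L,
\end{equation}
for some $\alpha\in L^\times$. The class of $\alpha$ in
$L^\times/L^{\times2}K^\times$ depends only on the orbit. The discriminant
of $Q_1$ is $\Nm(\alpha)$ modulo squares.

A pencil, or a model, is {\em soluble} if $Q_1$ and $Q_2$ have a common
isotropic subspace of dimension $g$. Then the $Q_i$ are split, since they
have square discriminant. If $\alpha$ is $1$, $T$ or $1+T$ then the span
of $u,Tu,\ldots,T^{g-1}u$ is such a subspace. We take an orbit with
$\alpha=1$ as base point. We now recall what we need from \cite{Wa} and
\cite[Sections 2--9]{BGW}.

\begin{thm}
\label{bgw}
Let $\mu$ be the kernel of the norm $\Res_{L/K}\mu_2\to\mu_2$. The
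stabiliser of a pencil with invariant $f$ is $J[2]=\mu/\mu_2$.
\begin{enumerate}
\item The orbits of pencils with invariant $f$ form the image of
  $H^1(K,\mu)$ in $H^1(K,J[2])$, that is, the kernel of the connecting
  map to $\Br(K)$. On this group $\alpha$ is a homomorphism onto the
  classes of square norm. Its kernel has order at most $2$, and has order
  $2$ if $f$ has Galois group $S_n$.
\item The soluble orbits form the image of $J(K)/2J(K)$. If $K=\Q$ then
  the orbits that are soluble at every place form $\Sel_2(J)$.
\item If $K=\Q_p$ and $f\in16\Z_p[x,z]$, then each soluble orbit contains
  a pencil with entries in $\Z_p$.
\item If $K=\Q_p$ with $p$ odd, then each pencil with entries in $\Z_p$
  and $v_p(\Delta)\le1$ is soluble.
\end{enumerate}
\end{thm}

We say that a non-singular model is {\em distinguished} if its class
$\alpha$ is one of $1$, $T$, $1+T$, $T(1+T)$.

\begin{lemma}
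\label{dist}
\begin{enumerate}
\item For each $b$ there are at most $8$ distinguished orbits, and they
  are soluble.
\item For a set of $b\in\bigcup\FF(B)$ of density one, there are exactly
  $8$, and $J_b(\Q)[2]=0$.
\item The points of $X(\Q)$ that are singular, or distinguished, or have
  $J_b(\Q)[2]\ne0$, form a thin set.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The soluble orbits form a group, and include those with $\alpha=1$,
$T$ or $1+T$. So this follows from Theorem~\ref{bgw}.

(ii) Write $f=c_1^2\prod(x+r_jz)$. The splitting field of the generic $f$
is obtained from $\overline\Q(c_1,r_1,\ldots,r_n)$ by adjoining square
roots of $\prod r_j$ and $\prod(1+r_j)$. The Galois group is $S_n$. Since
$n\ge4$, none of $r_1r_2$, $(1+r_1)(1+r_2)$ and their product is a square
in this field. By Hilbert's irreducibility theorem \cite{Se} these
properties persist for a set of $b$ of density one. They imply that the
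four classes $\alpha$ are distinct, that each accounts for two orbits,
and that $J_b(\Q)[2]=0$.

(iii) The geometric fibres of $Y\to\BB$ over non-singular points are
$H$-orbits, and so are irreducible. The points with Galois group smaller
than $S_n$ therefore form a thin set. For each of the four values of
$\alpha$, the lines $\langle u\rangle\subset W$ for which~\eqref{alpha}
holds up to a scalar form a finite cover of the non-singular locus of
$X$. We must check that it has no rational section. On a non-empty open
subset of $\BB(\Q_p)$ the $r_j$ and $1+r_j$ are all squares in $\Q_p$.
There we have at most $2$ distinguished orbits, but at least $2^{2g}\ge4$
soluble orbits. So the models that are not distinguished over $\Q_p$ are
Zariski dense, as required.
\end{proof}

We put $Y_p=Y(\Z_p)$ for $p$ odd, and
$Y_2=\bigcup_{j=0}^{n+2}2^{-j}Y(\Z_2)$. The next result is the analogue
of the minimisation theorem in \cite[Section 5]{FR}.

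\begin{thm}
\label{minthm}
\begin{enumerate}
\item A non-singular soluble model over $\Q_p$, with minimal invariants,
  is $H(\Q_p)$-equivalent to a point of $Y_p$.
\item A non-singular model over $\R$, with invariants of height at most
  $1$, is $H(\R)$-equivalent to a model of norm $O(1)$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) An integral lattice (even if $p=2$) in a split quadratic space is
contained in a maximal one, and this is isometric to $V_0\otimes\Z_p$. So
an integral pencil with $Q_1,Q_2,Q_3$ split (and even if $p=2$) comes
from integral matrices $M_i$. We apply Theorem~\ref{bgw}(iii) to $4w$,
and then double the basis vectors to make the forms even. This shows that
$2^{n+2}w$ is equivalent to a vector in $\wedge^nV\otimes\Z_p$. By
minimality no model equivalent to $w$ is divisible by $p$.

(ii) We factor $f$ into real linear and quadratic forms with bounded
coefficients. The pencil is an orthogonal sum of blocks of size $1$ and
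$2$, and we may rescale these so that their determinants are the factors,
up to sign. The blocks are then $\pm(\lambda x+\lambda'z)u^2$ with
$\lambda,\lambda',u$ real, or $\operatorname{Re}((\lambda x+\lambda'z)u^2)$
with $\lambda,\lambda',u$ complex, where $\lambda$ and $\lambda'$ are
bounded. The change of basis has determinant $\pm1$, and we may arrange
that it is $1$. Diagonalising each $Q_i$ by an orthogonal matrix shows
that the $M_i$ may be chosen bounded.
\end{proof}

Let $Z\subset X$ be the locus where $\Delta=0$ and at least one of the
following holds: some $c_i$ vanishes; $f$ has a triple root or two double
roots (or is zero); some member of the pencil has corank at least $2$.
For large $p$ the reduction of $Z$ mod $p$ has the same description.

\begin{lemma}
\label{codim}
The locus $Z$ has codimension at least $2$. The proportion of points in
$X(\Z/p^2\Z)$ with $\Delta=0$ is $O(p^{-2})$.
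\end{lemma}
\begin{proof}
The divisor $c_i=0$ generates the Picard group, and so is irreducible. It
is not contained in $\Delta=0$. Where $c_1c_2c_3\ne0$, the map from
triples $(M_1,M_2,M_3)$ to pencils is smooth. On the space of pencils,
$\Delta=0$ is a reduced irreducible hypersurface, whose general member is
a line simply tangent to the determinantal hypersurface at one smooth
point. This proves the first statement, and shows that $\Delta=0$ is a
reduced divisor on $X$. The second statement follows by Hensel's lemma.
\end{proof}

\begin{lemma}
\label{mult}
Let $p$ be large, let $w\in Y(\Z_p)$ be non-singular, and put
$m=v_p(\Delta)$. Suppose that $m\le1$, or that $w$ mod $p$ is not in $Z$.
Then there are at most $m+2$ cosets $H(\Z_p)h$ with $hw\in Y(\Z_p)$. If
$m\le1$ there is only one.
\end{lemma}
\begin{proof}
The coset is determined by the lattices
$\Lambda_i=(h_iM_i)^{-1}(V_0\otimes\Z_p)$ in $W$, up to a common scalar.
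Here $\Lambda_i$ is self-dual for $\nu Q_i$. On
$\Lambda=\bigcap\Lambda_i$ the pencil $(\nu Q_1,\nu Q_2)$ is integral,
with invariant $f$ up to a unit. Each $\nu Q_i$ has corank at most $1$ on
$\Lambda/p\Lambda$, since either $m\le1$ or $p\nmid c_i$. So $\Lambda$ is
the orthogonal sum of a unimodular lattice and a line, and has only one
self-dual overlattice. It therefore suffices to count the possibilities
for $\Lambda$ and $\nu$.

We choose generators $Q,Q'$ for the pencil with $\disc Q$ a unit. Then
$\Lambda$ is self-dual for $\nu Q$, and is a module over
$\Z_p[Q^{-1}Q']=R_1\times R_2$, where $R_1$ is \'etale and non-zero, and
$R_2$ has rank $0$ or $2$. The $R_1$-part shows that $v_p(\nu)$ is even,
so we may suppose $\nu$ is a unit. The $R_1$-part is then unique. The
$R_2$-part is a principal ideal for one of at most $m/2+1$ orders
$R\supset R_2$. Two self-dual principal ideals for $R$ differ by an
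element of order dividing $2$ in $(R\otimes\Q_p)^\times/R^\times$. There
are at most two such elements, and only one if $R$ is maximal.
\end{proof}

Let $dw$ be a non-zero $\SO(V)$-invariant top form on $Y$, and $dh$ a
non-zero invariant top form on $H$, both defined over $\Q$. Let $db$ be
the standard form on $\BB$. We use the same symbols for the associated
measures.

\begin{lemma}
\label{jac}
There exists $\kappa\in\Q^\times$ such that, for every place $v$ and every
measurable $\Phi\ge0$,
\[ \int_{Y(\Q_v)}\Phi\,dw=|\kappa|_v\int_{\BB(\Q_v)}
   \frac1{|J_b(\Q_v)[2]|}\sum_w\int_{H(\Q_v)}\Phi(hw)\,dh\,db, \]
where the sum is over the orbits with invariants $b$.
\end{lemma}
\begin{proof}
We must show that $dw=\kappa\,dh\wedge db$. We work up to constants. The
form $dw$ is the quotient of $dM_1\,dM_2\,dM_3/d(Q_1+Q_2+Q_3)$ by the
invariant form $d\gamma$ on $\SL_n$. Comparing weights for the action of
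$\operatorname{GL}_n$ gives $dM_i=c_i^{-1}dQ_i\wedge dh_i$. The ratio of
$dQ_1\,dQ_2$ to $d\gamma\wedge df$ is an invariant unit on $\Delta\ne0$,
and so a power of $\Delta$. It is homogeneous of degree zero, and hence
constant. Finally $df=c_1c_2c_3\,db$.
\end{proof}

\section{Points on the isotropic Grassmannian}
\label{sec:grass}

The {\em height} of $x\in X(\Q)$ is the Euclidean norm $|w|$ of a
primitive vector representing it. Manin's conjecture for flag varieties
was proved in \cite{FMT}, and Peyre \cite[Section 6.2]{Pe} showed that the
rational points are equidistributed for the Tamagawa measure. It follows
by \cite[Theorem 1.2]{BL} that thin sets have density zero. Written on
the universal torsor $Y$, where no convergence factors are needed, these
results take the following form.

\begin{thm}
\label{peyre}
For each place $v$ let $\Phi_v$ be a bounded function on $Y(\Q_v)$,
continuous outside a closed set of measure zero. Suppose that
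$\Phi_\infty$ is even with bounded support, that $\Phi_p$ is
$\Z_p^\times$-invariant and supported on $Y_p$, and that $\Phi_p$ is the
characteristic function of $Y(\Z_p)$ for almost all $p$. Then
\[ \lim_{B\to\infty}B^{-N}\sum_{w\in Y(\Q)}\Phi_\infty(w/B)\prod_p\Phi_p(w)
   =\prod_v\int\Phi_v\,dw. \]
A thin subset of $X(\Q)$ has $o(B^N)$ points of height at most $B$.
\end{thm}

In this section we prove the following sieve estimates. The first is a
version of the sieve of Ekedahl \cite{Ek}; see \cite{Bh} for affine space
and \cite{BHB} for quadrics.

\begin{thm}
\label{sieve}
Consider the points $x\in X(\Q)$ of height at most $B$.
\begin{enumerate}
\item For each $\theta>0$, only $o(B^N)$ of them reduce into $Z$ modulo
  some prime $p>B^\theta$.
\item There exists $\theta>0$ such that at most
  $(\varepsilon(M)+o(1))B^N$ of them have $p^2\mid\Delta$ for some prime
  $M<p\le B^\theta$. Here $\varepsilon(M)\to0$ as $M\to\infty$.
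\end{enumerate}
\end{thm}

Let $G=\Spin(V)$ and $\Gamma=G(\Z)$. We fix a complete isotropic
co-ordinate flag $F_1\subset\cdots\subset F_{3n/2}$, with Iwasawa
decomposition $G(\R)=\KK AU(\R)$. Let $\delta(a)$ be the determinant of
$a\in A$ acting on the Lie algebra of $U$. The group $\Gamma$ acts
transitively on the rational flags of this type. The $A$-part of
$\gamma\in\Gamma$ records the covolumes of the lattices $\gamma F_j$.

Let $P$ be the stabiliser of $x_0=F_n$. The derived group of its Levi
factor is $G_0=\SL_n\times\Spin_n$. Let $a_B\in A$ be the element
centralising $G_0$ that multiplies $F_n$ by $S=B^{1/n}$. Then
$\delta(a_B)=B^N$. For $\Omega\subset P(\R)$ compact we put
$\Gamma(B,\Omega)=\Gamma\cap\KK a_B\Omega$. If
$\gamma\in\Gamma(B,\Omega)$ then $\gamma F_j$ has covolume
$\asymp S^{\min(j,n)}$.

\begin{lemma}
\label{pack}
\begin{enumerate}
\item Let $\Omega\subset G(\R)$ be compact. For all $a\in A$, the set
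  $\Gamma\cap\Omega aU(\R)$ meets $O_\Omega(\delta(a))$ cosets
  $\gamma U(\Z)$.
\item Given $\varepsilon>0$ there is a compact set $\Omega\subset P(\R)$
  such that, for all $B$, all but $\varepsilon B^N$ of the points of
  height at most $B$ lie in $\Gamma(B,\Omega)x_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We pick one element $\gamma=\omega_\gamma au_\gamma$ from each coset.
Let $U_1\subset U(\R)$ be a compact neighbourhood of the identity. The
sets $a^{-1}U_1au_\gamma$ have volume $\asymp\delta(a)^{-1}$. If the set
for $\gamma$ meets the right translate by $u\in U(\Z)$ of the set for
$\gamma'$, then $\gamma'u\gamma^{-1}$ lies in a fixed compact set. So these
sets map to the compact quotient $U(\R)/U(\Z)$ with bounded multiplicity.

(ii) Let $x$ have height $\asymp B'$. By reduction theory for $G_0$ we
have $x=\gamma x_0$, where $\gamma\in\KK a_{B'}a'U(\R)$, and
$a'\in A\cap G_0(\R)$ is bounded above on each simple root of $G_0$. Then
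$\delta(a')\ll\exp(-c\|\log a'\|)$ for some $c>0$. We sum (i) over dyadic
ranges for $B'$ and unit boxes for $\log a'$. This shows that, outside a
set of $\varepsilon B^N$ points, $B/B'$ and $\log a'$ are bounded in terms
of $\varepsilon$. Multiplying $\gamma$ on the right by $U(\Z)$ makes its
$U$-part bounded too.
\end{proof}

The proof of the next lemma is the usual argument by mixing, as in
\cite{EM}.

\begin{lemma}
\label{cong}
There exists $c>0$ such that, for every $q$ and every
$\Sigma\subset G(\Z/q\Z)$, the number of $\gamma\in\Gamma(B,\Omega)$
reducing into $\Sigma$ is
\[ \ll_\Omega B^N|\Sigma|\left(|G(\Z/q\Z)|^{-1}+B^{-c}\right). \]
\end{lemma}
\begin{proof}
Let $\Gamma(q)$ be the kernel of the surjection $\Gamma\to G(\Z/q\Z)$. We
bound the contribution of one coset $\gamma_0\Gamma(q)$. Let $\psi$ be the
characteristic function of a large compact right $\KK$-invariant set,
depending on $\Omega$. The functions
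\[ \Psi(y)=\sum_{\gamma\in\Gamma(q)}\psi(\gamma y),\qquad
   \Psi'(y)=\sum_{\gamma\in\gamma_0\Gamma(q)}\psi(\gamma^{-1}y) \]
on $\Gamma(q)\backslash G(\R)$ have bounded $L^2$-norms. The group $G(\R)$
is simple of rank at least $2$. So its $\KK$-invariant matrix coefficients
decay at a polynomial rate, uniformly over all unitary representations
without fixed vectors \cite{Co}. Therefore
\[ \sum_{\gamma\in\gamma_0\Gamma(q)}\int_{G(\R)}\psi(y)\psi(\gamma^{-1}ya_B)\,dy
   =\int\Psi(y)\Psi'(ya_B)\,dy\ll|G(\Z/q\Z)|^{-1}+B^{-c}. \]
If $\gamma=ka_B\omega\in\Gamma(B,\Omega)$, then the integrand on the left
is $1$ whenever $y=ky'$ with both $y'$ and $a_B^{-1}y'a_B$ close to the
identity. This set has volume $\gg B^{-N}$.
\end{proof}

\begin{ProofOf}{Theorem~\ref{sieve}}
By Lemma~\ref{pack}(ii) we may restrict to points $\gamma x_0$ with
$\gamma\in\Gamma(B,\Omega)$, for a fixed $\Omega$. For (ii) we apply
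Lemma~\ref{cong} with $q=p^2$. By Lemma~\ref{codim} the count is
\[ \ll_\Omega B^N\sum_{M<p\le B^\theta}\left(p^{-2}+p^{2\dim G}B^{-c}\right), \]
and it suffices to take $\theta$ small.

For (i) we use the lines $\{W:W_-\subset W\subset W_+\}$ on $X$, where
$W_-$ and $W_+$ are isotropic of dimensions $n-1$ and $n+1$. Let $\ell_0$
be the line given by $F_{n-1}\subset F_{n+1}$. The group $G_0$ is
transitive on the lines through $x_0$. We put $Z_0=Z$, and let $Z_{k+1}$
be the set of points $x$ such that every line through $x$ lies in $Z_k$.
These closed sets decrease. They are eventually empty, since any two
points of $X$ are joined by a chain of lines. As $G_0(\Z)$ is Zariski dense
in $G_0$, there is a finite set $\MM\subset G_0(\Z)$ such that, for all
$k$ and all $\gamma\in G$,
\[ \gamma x_0\in Z_{k+1}\iff\gamma\gamma'\ell_0\subset Z_k
   \text{ for all }\gamma'\in\MM. \]
The same then holds modulo all large primes. So if $\gamma x_0$ lies in
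$Z$ mod $p$ then, for some $k$ and some $\gamma'\in\MM$, it lies in $Z_k$
mod $p$ while the line $\gamma\gamma'\ell_0$ does not.

Since $Z$ has codimension at least $2$, the lines meeting $Z$ lie on a
proper hypersurface $D=0$ in the variety of lines. The $\gamma$ with
$D(\gamma\gamma'\ell_0)=0$ for some $\gamma'\in\MM$ number $o(B^N)$. This
follows from Lemma~\ref{cong}, with $q$ a large fixed prime, on letting
$q\to\infty$.

Now let $\ell=\gamma\ell_0$ with $\gamma\in\Gamma(B,\Omega\MM)$. The rational
points of $\ell$ correspond to the primitive vectors $\pm y$ in the rank
$2$ lattice $\gamma F_{n+1}/\gamma F_{n-1}$, and have height
$\asymp S^{n-1}|y|$. This lattice has covolume $\asymp S$, and a primitive
vector of length $\asymp S$. It therefore has a basis of length $O(S)$,
and so has $\gg S$ primitive vectors of length $\asymp S$. Using these
vectors to replace $\gamma F_n$, we obtain $\gg S$ flags whose $A$-parts
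lie in a fixed compact multiple of $a_B$. Different lines give different
flags. By Lemma~\ref{pack}(i) there are $O(B^N/S)$ such lines $\ell$.

Suppose that $D(\ell)\ne0$. If $\ell$ meets $Z$ mod $p$ then
$p\mid D(\ell)$. Since $D(\ell)\ll B^{O(1)}$, this happens for
$O_\theta(1)$ primes $p>B^\theta$. If $\ell\not\subset Z_k$ mod $p$ then
$\ell$ has $O(1)$ points in $Z_k$ mod $p$. Each of these confines $y$ to a
sublattice of index $p$, which contains $O(S/p+1)$ primitive vectors of
length $O(S)$. The total count is
$\ll(B^N/S)(SB^{-\theta}+1)=o(B^N)$.
\end{ProofOf}

\section{The cusp}
\label{sec:cusp}

Let $\YY$ be the set of models over $\Q$ that lie in $Y_p$ for every $p$,
are non-singular, and are not distinguished. It is preserved by $H(\Z)$.
Each point of $X(\Q)$ has $O(1)$ representatives in $\YY$.

\begin{thm}
\label{cusp}
The function
\[ h\mapsto\sup_{B>0}B^{-N}\,|\{w\in\YY:|h^{-1}w|\le B\}| \]
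is integrable on $H(\Z)\backslash H(\R)$.
\end{thm}

Let $t=(t_{ij})$ be real numbers, for $1\le i\le3$ and $1\le j\le g+1$.
We write $[t]$ for the transformation that multiplies $e_j$ and $e_j'$ in
the $i$th copy of $V_0$ by $\exp(-t_{ij})$ and $\exp(t_{ij})$. By reduction
theory, $H(\Z)\backslash H(\R)$ is covered by a Siegel set on which
$|h^{-1}w|\asymp|[t]w|$, where
$t_{i1}\ge\cdots\ge t_{ig}\ge|t_{i,g+1}|$. The Haar measure pushes forward
to $O(e^{-\rho(t)}dt)$, where
\[ \rho(t)=\sum_{i,j}(n-2j)t_{ij}. \]
Swapping $e_{g+1}$ and $e'_{g+1}$ in the $i$th copy preserves $\YY$, so we
may suppose that all $t_{ij}\ge0$.

We arrange all $3n/2$ numbers $t_{ij}$ in decreasing order, keeping the
given order for each $i$. There are finitely many orderings, and we fix
one. Let $E_k$ be the span of the first $k$ vectors $e_j$ in this ordering.
Let $U$ now be the unipotent radical of the stabiliser of the flag $(E_k)$.
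Each $U$-orbit on $X$, or {\em cell}, contains a unique co-ordinate
subspace $x_\sigma$. The weights of $t$ on the tangent space to $X$ at
$x_\sigma$ are $\le0$ along the cell, and $\ge0$ in the normal directions.
Let $\nu_\sigma(t)$ be the sum of the normal weights. This is a linear
function of $t$.

\begin{lemma}
\label{cell}
The number of $w\in Y(\Z)$ lying over the cell of $x_\sigma$, with
$|[t]w|\le B$, is $O(B^Ne^{\nu_\sigma(t)})$.
\end{lemma}
\begin{proof}
Let $w_\sigma\in Y(\Z)$ lie over $x_\sigma$, and write
$[t]w_\sigma=e^{\beta}w_\sigma$. Let $U_\sigma\subset U$ be the product of
root groups that acts simply transitively on the cell. We define
\[ v_t(B)=\vol\Big\{u\in U_\sigma(\A):
   |[t]u_\infty w_\sigma|\prod_p|u_pw_\sigma|_p\le B\Big\}. \]
The translates by $U_\sigma(\Q)$ of a set
$U_1\times U_\sigma(\widehat\Z)$ tile $U_\sigma(\A)$, where $U_1$ is
bounded. Moreover $[t]U_1[t]^{-1}$ is bounded independently of $t$. So,
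for some constant $C$, the count in the lemma lies between constant
multiples of $v_t(B/C)$ and $v_t(CB)$. Taking $t=0$ gives
$v_0(B)\ll B^N$ for all $B>0$, by Theorem~\ref{peyre}.

The sum of all the weights at $x_\sigma$ is $-N\beta$. So the weights
along the cell have sum $-N\beta-\nu_\sigma(t)$. Conjugating $u_\infty$ by
$[t]$ now gives
$v_t(B)=e^{N\beta+\nu_\sigma(t)}v_0(Be^{-\beta})\ll B^Ne^{\nu_\sigma(t)}$.
\end{proof}

Let $t^{(k)}$ be the vector whose first $k$ entries, in our ordering, are
$1$, and whose other entries are $0$.

\begin{lemma}
\label{weights}
Suppose that the cell of $x_\sigma$ contains a rational point $W$ that is
non-singular and not distinguished. Then
$\rho(t^{(k)})-\nu_\sigma(t^{(k)})\ge1$ for all $1\le k\le3n/2$.
\end{lemma}
\begin{proof}
The space $E_k$ is a sum of isotropic subspaces of the three copies of
$V_0$, say of dimensions $k_1,k_2,k_3$. Pulling these back by the $M_i$
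gives subspaces $I_i\subset W$, with $I_i$ isotropic for $Q_i$. Let
\[ R=I_1\cap I_2\cap I_3\subset W,\qquad
   R'=Q_1I_1+Q_2I_2+Q_3I_3\subset W^* \]
have dimensions $r$ and $s$. Then $R=W\cap E_k$, and the annihilator of
$R'$ is $W\cap E_k^\perp$. So $r$ and $s$ are constant on the cell, and
$r+s\le n$.

The weights $-1,0,1$ of $t^{(k)}$ occur in $x_\sigma$ with multiplicities
$r$, $n-r-s$, $s$. In $x_\sigma^\perp/x_\sigma$ each of $\pm1$ occurs
$k-r-s$ times. Adding up the positive weights on
$\Hom(x_\sigma,x_\sigma^\perp/x_\sigma)\oplus\wedge^2x_\sigma^*$ gives
\[ \nu_\sigma(t^{(k)})=rn+(n-r-s)(k-s)+r(r-1). \]
On the other hand $\rho(t^{(k)})=\sum k_i(n-1-k_i)$. We put $e=s-r$ and
$y_i=k_i-r$, so that $0\le y_i\le e$. The difference we must bound is
\begin{equation}
\label{defect}
 d=e(n-e)-2r+\sum_{i=1}^3y_i(e-1-y_i).
\end{equation}

Since $L$ is \'etale, a non-zero $T$-stable subspace of $W$ cannot be
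isotropic. If $e=0$ then $Q_1R=Q_2R$, so $R=0$ and $k=0$. Therefore
$e\ge1$. Let $j$ be the number of $i$ with $y_i=e$, equivalently with
$Q_iI_i=R'$. These $i$ contribute $-e$ to the sum in~\eqref{defect}, and
the other terms are non-negative.

\medskip

\paragraph{{\bf Case $j=0$}}
Since $2r\le n-e$ we have $d\ge(e-1)(n-e)$. This is positive unless $e=1$
or $e=n$. If $e=1$ then $d=n-1-2r$ is odd, and so positive. If $e=n$ then
$r=0$, and some $y_i$ satisfies $1\le y_i\le n/2\le n-2$. Its term
in~\eqref{defect} is positive.

\medskip

\paragraph{{\bf Case $j\ge1$}}
We have $s\le n/2$, and
\[ d\ge(e-1)(n-e)+(n-2s)-(j-1)e. \]
If $j\ge2$ then $s<n/2$, since otherwise two of the $I_i$ would equal the
annihilator of $R'$, and this space would be $T$-stable. Suppose that
$e\ge2$. If $j=1$ then $d>0$. If $j\ge2$ then $n-e\ge e+2$, and so
$d\ge e(e-1)>0$.

It remains to consider $e=1$. Then $d>0$ unless $(j,s)=(1,n/2)$ or
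$(3,n/2-1)$. We show that in these two cases $W$ is distinguished. We
have $R+TR\subset Q_1^{-1}R'$, and the latter has dimension $r+1$. The
dimensions of $R$, $R\cap T^{-1}R$, $R\cap T^{-1}R\cap T^{-2}R,\ldots$
therefore drop by at most one at each step. They reach zero, as $R$
contains no non-zero $T$-stable subspace. It follows that
\[ Q_1^{-1}R'=\langle u,Tu,\ldots,T^{s-1}u\rangle \]
for some $u\ne0$. (This is clear if $r=0$.) We define $\alpha\in L$
by~\eqref{alpha}, noting that $\alpha\ne0$. We write $Q_i=Q_1l_i$, where
$(l_1,l_2,l_3)=(1,T,-1-T)$. For each of the $j$ indices $i$ with
$Q_iI_i=R'$, the space $R'$ is isotropic for $Q_i^{-1}$. This says that
\[ \tau(\alpha T^a/l_i)=0\quad\text{ for }0\le a\le2s-2. \]
Let $l$ be the product of these $j$ elements $l_i$. In both cases it
follows that $\tau(\alpha T^a/l)=0$ for $0\le a\le n-2$. Hence $\alpha/l$
is a non-zero rational number. So $\alpha$ is a unit, $u$ generates $W$,
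and $W$ is distinguished.
\end{proof}

\begin{ProofOf}{Theorem~\ref{cusp}}
We have $t=\sum_k\lambda_kt^{(k)}$ with $\lambda_k\ge0$ and
$\sum\lambda_k=\max t_{ij}$. By Lemma~\ref{weights}, each cell meeting
$\YY$ has $\nu_\sigma(t)\le\rho(t)-\max t_{ij}$. By Lemma~\ref{cell} the
function in the theorem is $O(\exp(\rho(t)-\max t_{ij}))$. This is
integrable against $e^{-\rho(t)}dt$.
\end{ProofOf}

\section{Changing the model at a node}
\label{sec:node}

In this section $p$ is a large prime and $b\in\BB(\Z_p)$ is non-singular.
We suppose that $p\nmid c_1c_2c_3$, and that $f$ mod $p$ has one double
root and no other multiple root. Then $\chi=\chi_1\chi_2$, where $\chi_2$
is the quadratic factor belonging to the double root, and correspondingly
$L\otimes\Q_p=L_1\times L_2$. Let $T_0=T-r_0$, where $r_0$ is the mean of
the roots of $\chi_2$. In $L_2$ we have $T_0^2=\pi$ for some $\pi\in\Z_p$
with $v_p(\pi)=v_p(\Delta)$.

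When $p^2\mid\Delta$ we would like to replace a model by one that reduces
into $Z$, so that Theorem~\ref{sieve}(i) applies. This is the strategy of
\cite{Bh}. It works directly if $p^3\mid\Delta$.

\begin{lemma}
\label{switch}
If $v_p(\Delta)\ge3$ then each $w\in Y(\Z_p)$ with invariants $b$ is
$H(\Q_p)$-equivalent to a model in $Y(\Z_p)$ that reduces into $Z$.
\end{lemma}
\begin{proof}
The form $Q_1$ is unimodular, so the lattice underlying the pencil is the
orthogonal sum of its parts for $\chi_1$ and $\chi_2$. If $w$ does not
reduce into $Z$ then $T_0$ is non-zero mod $p$ on the second part. This
part is then free over $\Z_p[T_0]$, and each unit in this ring is a scalar
times a square. So there is a basis $u,T_0u$ in which, up to a common
unit,
\[ Q_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
   Q_2-r_0Q_1=\begin{pmatrix}1&0\\0&\pi\end{pmatrix}. \]
In the basis $pu,p^{-1}T_0u$ the first matrix is unchanged, and the second
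is divisible by $p$. The new pencil comes from an integral model, as in
the proof of Theorem~\ref{minthm}(i).
\end{proof}

If $v_p(\Delta)=2$ then this argument fails, and we change the rational
orbit instead. We compare Selmer groups whose local conditions differ at
one prime, a technique familiar from \cite{MR}.

We note first that $H$ is split, and so
$H(\A_{\rm fin})=H(\widehat\Z)H(\Q)$. Therefore any changes of model made
at finitely many primes can be realised, up to the action of
$H(\widehat\Z)$, by a single element of $H(\Q)$.

\begin{thm}
\label{duality}
Suppose in addition that $b\in\bigcup\FF(B)$ and $v_p(\Delta)=2$. Then at
least $2^{-4g}|\Sel_2(J_b)|$ of the $H(\Q)$-orbits with invariants $b$
contain a model in $\YY$ that reduces into $Z$ mod $p$.
\end{thm}
\begin{proof}
Both $L_1$ and $L_2$ are unramified, and hence so is $J[2]$ at $p$. The
unramified subgroup $\mathcal U\subset H^1(\Q_p,J[2])$ is its own
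annihilator for the Tate pairing. Its elements come from $H^1(\F_p,\mu)$,
and so are orbits with $\alpha=(\alpha_1,\alpha_2)$ a unit. Let $\eta_p$ be
an orbit over $\Q_p$ with $\alpha=(1,p)$. The Weil pairing is induced by
the standard pairing on $\Res\mu_2$. So the Tate pairing of an element of
$\mathcal U$ with $\eta_p$ is the Hilbert symbol $(\Nm\alpha_2,p)_p$.

Let $\Sel'$ be the group of classes in $H^1(\Q,J[2])$ that lie in
$\mathcal U$ at $p$, and are soluble at all other places. We claim that
$\Sel'$ is orthogonal to $\eta_p$. A class in $\Sel'$ has trivial image in
$\Br(\Q_v)$ for all $v$. So by Theorem~\ref{bgw}(i) it is represented by a
pencil over $\Q$. The form $Q_1$ has square discriminant, and is split at
all places other than $p$. By Hilbert reciprocity it is also split at $p$.
Up to scaling, it is there the form $\Tr(\alpha xy/\chi'(T))$. Now
$\chi'(T)$ is a unit in $L_1$, and $p$ times a unit in $L_2$. So $Q_1$ is
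the sum of a unimodular form and $p^{-1}$ times a unimodular binary form.
Since $Q_1$ is split, the binary form is hyperbolic. Its discriminant is
$\Nm(\alpha_2/\chi_1(T))$, and $\Nm\chi_1(T)\equiv\chi_1(r_0)^2\pmod p$.
So $\Nm\alpha_2$ is a square, which proves the claim.

The local conditions defining $\Sel'$ are self-dual. By Poitou--Tate
duality \cite[Theorem I.4.10]{Mi}, the claim shows that there exists
$\eta\in H^1(\Q,J[2])$ that lies in $\eta_p+\mathcal U$ at $p$, and is
soluble at all other places. Since $|H^1(\Q_p,J[2])|\le2^{4g}$, at least
$2^{-4g}|\Sel_2(J)|$ elements $\xi\in\Sel_2(J)$ are trivial at $p$. We show
that each class $\eta+\xi$ gives an orbit as required.

As before, $\eta+\xi$ is represented by a pencil over $\Q$. At $p$ we may
take $\alpha=(\alpha_1,p\alpha_2)$ with $\alpha_1$ and $\alpha_2$ units.
Then $\alpha/\chi'(T)$ is a unit, so the pencil is integral on the maximal
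order of $L_1\times L_2$. Rescaling a basis vector by a unit puts this
integral pencil in the correct orbit. The $Q_i$ are unimodular with square
discriminant, and so are split at $p$. They are split at the other places
by solubility, and hence over $\Q$. Thus we obtain an orbit of models.

Since $T_0$ is divisible by $p$ in the maximal order of $L_2$, the form
$Q_2-r_0Q_1$ has corank $2$ mod $p$. This gives a model in $Y(\Z_p)$
reducing into $Z$. At the other primes we use Theorem~\ref{minthm}(i).
Finally $T$ and $1+T$ are units at $p$, whereas the valuation of $\alpha$
has different parities on $L_1$ and $L_2$. So the orbit is not
distinguished.
\end{proof}

\section{The average size of the Selmer group}
\label{sec:avg}

Let $\BB_p$ be the set of minimal points of $\BB(\Z_p)$, and let
$\BB_\infty$ be the set of real points of height at most $1$. An
elementary sieve shows that
\[ |\FF(B)|\sim\mathfrak vB^N,\qquad\text{ where }\quad
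   \mathfrak v=\prod_v\vol(\BB_v)>0. \]
By Lemma~\ref{dist} the distinguished orbits contribute $8$ to the average.
We must show that the other Selmer elements contribute $16$.

We first choose weights. Let $\psi_p$ be the characteristic function of
$Y_p$. Let $\psi_\infty$ be a continuous even function of bounded support,
with values in $[0,1]$, that equals $1$ on a large ball. If
$w\in Y(\Q_v)$ is non-singular and soluble, with invariants in $\BB_v$,
then we put
\[ \Phi_v(w)=\psi_v(w)\Big/\int_{H(\Q_v)}\psi_v(hw)\,dh. \]
Otherwise we put $\Phi_v(w)=0$. The denominator is finite, since
non-singular orbits are closed with finite stabilisers. By
Theorem~\ref{minthm} it is at least $\vol H(\Z_p)$ if $v=p$, and is bounded
below if $v=\infty$. So $\Phi_v$ is bounded, and it is continuous outside a
closed set of measure zero. Its integral over each non-singular soluble
orbit with invariants in $\BB_v$ is $1$. Since
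$|J(\Q_v)/2J(\Q_v)|=|2|_v^{-g}|J(\Q_v)[2]|$, Lemma~\ref{jac} and the product
formula give
\begin{equation}
\label{mass}
\prod_v\int\Phi_v\,dw=\prod_v|2^{-g}\kappa|_v\vol(\BB_v)=\mathfrak v.
\end{equation}

Let $\Phi=\prod\Phi_v$. For $M$ large, let $\Phi^M$ be the function
obtained from $\Phi$ on replacing $\Phi_p$ by $\psi_p/\vol H(\Z_p)$ for all
$p>M$. Then $\Phi\le\Phi^M$. By Theorem~\ref{bgw}(iv) and
Lemma~\ref{mult}, we have equality unless $p^2\mid\Delta$ for some $p>M$.
The functions $\Phi^M$ are bounded independently of $M$. Since $Y(\Z_p)$
and $H(\Z_p)$ both have volume $1+O(p^{-2})$, it follows
from~\eqref{mass} that $\int\Phi^M\to\mathfrak v$ as $M\to\infty$.

For an $H(\Z)$-invariant subset $\cS\subset\YY$ we define
\[ I(\Phi,\cS)=\frac{\vol H(\widehat\Z)}{B^N}\int_{H(\Z)\backslash H(\R)}
   \sum_{w\in\cS}\Phi_\infty(h^{-1}w/B)\prod_p\Phi_p(w)\,dh, \]
and likewise for $\Phi^M$. When $\cS=\YY$ this is an integral over
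$H(\Q)\backslash H(\A)$, and it unfolds to a sum of orbital integrals. By
Lemma~\ref{orbits} and Theorem~\ref{bgw}(ii) we obtain
\begin{equation}
\label{unfold}
 I(\Phi,\YY)=B^{-N}\sum_{b\in\FF(B)}
 \frac{|\{\xi\in\Sel_2(J_b):\xi\text{ not distinguished}\}|}{|J_b(\Q)[2]|}.
\end{equation}

Theorem~\ref{cusp} allows us to use dominated convergence in these
integrals. So the estimates of Section~\ref{sec:grass} may be applied for
one $h$ at a time. In particular thin sets contribute $o(1)$, and by
Lemma~\ref{dist}(iii) the denominator in~\eqref{unfold} may be ignored.
The fundamental group of $H$ has order $16$, and $H$ is split, so its
Tamagawa number is $16$ by Ono's formula \cite{On}. Theorem~\ref{peyre} and
Lemma~\ref{dist}(iii) now give
\begin{equation}
\label{mainterm}
 \lim_{B\to\infty}I(\Phi^M,\YY)=16\int\Phi^M.
\end{equation}

\begin{lemma}
\label{tail}
Let $\cS_M$ be the set of $w\in\YY$ with $p^2\mid\Delta$ for some $p>M$.
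Then $\limsup_{B\to\infty}I(\Phi^M,\cS_M)\to0$ as $M\to\infty$.
\end{lemma}
\begin{proof}
We take $\theta$ as in Theorem~\ref{sieve}(ii). By that theorem and
dominated convergence, the models with $p^2\mid\Delta$ for some
$M<p\le B^\theta$ make a contribution whose limsup tends to zero as
$M\to\infty$. Let $\ZZ$ be the set of $w\in\YY$ that reduce into $Z$ modulo
some prime $p>B^\theta$. By Theorem~\ref{sieve}(i) and dominated
convergence we have, for each fixed $C$,
\begin{equation}
\label{zsmall}
 \int_{H(\Z)\backslash H(\R)}|\{w\in\ZZ:|h^{-1}w|\le CB\}|\,dh=o(B^N).
\end{equation}
So $I(\Phi^M,\ZZ)=o(1)$.

Let $z(b)$ be the number of $H(\Q)$-orbits with invariants $b$ that meet
$\ZZ$. We take $C$ large. If $\hgt(b)\le B$ then, by
Theorem~\ref{minthm}(ii), each of these orbits contributes $\gg1$ to the
left hand side of~\eqref{zsmall}. Therefore
\begin{equation}
\label{zsum}
 \sum_{b\in\FF(B)}z(b)=o(B^N).
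\end{equation}

Let $\cS$ be the set of the remaining models in $\cS_M$ that contribute to
$I(\Phi^M,\cS_M)$. Their invariants $b$ lie in $\FF(B)$. Let $\Sigma(b)$ be
the non-empty set of primes $p>M$ with $p^2\mid\Delta$. These primes exceed
$B^\theta$, and satisfy the hypotheses of Section~\ref{sec:node}. Since
$\Delta\ll B^{O(1)}$, both their number and their exponents in $\Delta$ are
$O(1)$. By Lemma~\ref{mult}, the orbital integral of $\Phi^M$ over each
orbit meeting $\cS$ is $O(1)$. In view of~\eqref{zsum}, it suffices to show
that $O(z(b))$ orbits with invariants $b$ meet $\cS$.

If $v_p(\Delta)\ge3$ for some $p\in\Sigma(b)$, then each of these orbits
meets $\ZZ$ by Lemma~\ref{switch}. Otherwise Theorem~\ref{duality} gives
$|\Sel_2(J_b)|\ll z(b)$. The orbits meeting $\cS$ are soluble at all places
outside $\Sigma(b)$, by the choice of $\Phi^M$ and
Theorem~\ref{bgw}(iv). So there are at most
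$2^{4g|\Sigma(b)|}|\Sel_2(J_b)|\ll z(b)$ of them.
\end{proof}

\begin{ProofOf}{Theorem~\ref{main}}
We have
\[ I(\Phi^M,\YY)-I(\Phi^M,\cS_M)\le I(\Phi,\YY)\le I(\Phi^M,\YY). \]
We let $B\to\infty$ and then $M\to\infty$. By~\eqref{mainterm} and
Lemma~\ref{tail} we find that $I(\Phi,\YY)\to16\mathfrak v$. So
by~\eqref{unfold} the average number of Selmer elements that are not
distinguished is $16$. Adding the $8$ distinguished elements gives $24$.
\end{ProofOf}

\begin{ProofOf}{Corollary~\ref{cor}}
The distinguished orbits are soluble over $\Q$. So by Lemma~\ref{dist}(ii),
for a set of $b$ of density one we have $|J_b(\Q)/2J_b(\Q)|\ge8$ and
$J_b(\Q)[2]=0$. The rank $r_b$ is then at least $3$. For every $b$ we have
$16(r_b-3)\le2^{r_b}\le|\Sel_2(J_b)|$, and averaging gives the bound $9/2$.
If the curves of rank at least $r$ have upper density $\lambda$, then
$8(1-\lambda)+2^r\lambda\le24$. The last statement is the case $r=5$.
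\end{ProofOf}

\begin{Remark}
The argument does not extend to a fourth marked point. Four members of a
pencil satisfy two linear relations, so $W$ would have to be isotropic for
two quadratic forms. We would then no longer be counting points on a flag
variety.
\end{Remark}

\end{document}
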